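\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[shortlabels]{enumitem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\title{Pointwise Convergence below the Schr\"odinger Threshold for Dispersive Equations with Homogeneous Symbol}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider Carleson's problem for $i\hbar\partial_tu+P(D)u=0$ in $\R^n$, $n\ge2$, when $P$ is homogeneous of degree $k>1$ and has positive definite Hessian. Almost everywhere convergence is known for data in $H^s$ with $s>\frac{n}{2(n+1)}$, and this exponent is sharp for the Schr\"odinger equation. We prove that, among analytic symbols, it is sharp only for quadratic forms. In particular, for the fractional Schr\"odinger equation of any order $k>1$, $k\ne2$, convergence holds for $s>\frac{n}{2(n+1)}-\delta_n$, with $\delta_n>0$ independent of $k$. The proof combines the discretized projection theorem with decoupling for the shadow boundaries of the graph of $P$.
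\end{abstract}

\maketitle

\section{Introduction}

Given $n\ge2$ and a real symbol $P\in C^\infty(\R^n\setminus\{0\})$, consider the problem
\[
i\hbar\partial_tu+P(D)u=0,\qquad u(\cdot,0)=f,
\]
with $\hbar=1/(2\pi)$ and $D=-i\hbar\partial$. Its solution is $T_tf(x)=\int\widehat f(\xi)\,e(x\cdot\xi+tP(\xi))\,d\xi$. Carleson's problem asks for the critical regularity
\[
s_c(P)=\inf\Big\{s\ge0\ \Big|\ \lim_{t\to0}T_tf=f\ \text{ a.e. for all } f\in H^s(\R^n)\Big\}.
\]
We call $P$ \emph{elliptic} if it is homogeneous of some real degree $k>1$ and $D^2P(\xi)$ is positive definite for all $\xi\neq0$. The model is $P(\xi)=|\xi|^k$. Our results are the following.

\begin{itemize}
\item Theorem~\ref{thm:fractional}: if $k\ne2$, then $s_c(|\xi|^k)$ is smaller than $\frac n{2(n+1)}$, uniformly in $k$.
\item Theorem~\ref{thm:rigidity}: an analytic elliptic symbol has $s_c(P)=\frac n{2(n+1)}$ only if it is a quadratic form.
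\item Theorem~\ref{thm:general}: the improvement holds for smooth symbols of finite type, and for fractal measures of dimension close to $n$.
\end{itemize}

\subsection{Motivation}

In one dimension $s_c(|\xi|^2)=1/4$, by the work of Carleson \cite{Ca} and Dahlberg and Kenig \cite{DK}. In higher dimensions, Bourgain's counterexample \cite{B16} and the estimates of Du, Guth and Li \cite{DGL} and Du and Zhang \cite{DZ} give
\begin{equation}\label{eq:schrodinger}
s_c(|\xi|^2)=\frac n{2(n+1)}.
\end{equation}
The endpoint is the subject of the recent preprints \cite{OAI}.

The positive results carry over to other elliptic symbols. After the work of Sj\"olin \cite{Sj} and Miao, Yang and Zheng \cite{MYZ}, Cho and Ko \cite{CK} adapted \cite{DGL,DZ} to show that $s_c(P)\le\frac n{2(n+1)}$. This has remained the best bound, and it has been open whether it is sharp for $|\xi|^k$; see \cite{EY}.

There were reasons to expect so. In one dimension the exponent does not depend on $k>1$ \cite{Sj}. On the torus, Eceizabarrena and Yu \cite{EY} proved that $s\ge\frac n{2(n+1)}$ is necessary for non-singular polynomial symbols, regardless of the degree. In $\R^n$, however, the counterexamples of higher degree due to An, Chu and Pierce \cite{ACP}, Eceizabarrena and Ponce-Vanegas \cite{EP}, and Chu and Pierce \cite{CP} all stay below that exponent.

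\subsection{Positive results}

We answer the question in the negative, in every dimension $n\geq2$.

\begin{thm}[The fractional Schr\"odinger equation]\label{thm:fractional}
There is $\delta_n>0$ such that
\[
s_c(|\xi|^k)\le\frac n{2(n+1)}-\delta_n\qquad\text{for all } k>1,\ k\ne2.
\]
\end{thm}

Thus $s_c(|\xi|^k)$ is discontinuous at $k=2$. More generally, the value \eqref{eq:schrodinger} characterizes the Laplacian up to a linear change of variables.

\begin{thm}[Rigidity]\label{thm:rigidity}
Let $P$ be elliptic and real analytic in $\R^n\setminus\{0\}$. If $P$ is a quadratic form, then $s_c(P)=\frac n{2(n+1)}$. Otherwise $s_c(P)<\frac n{2(n+1)}$.
\end{thm}

Both theorems follow from a result for smooth symbols of \emph{type $m$}. This is a non-degeneracy condition given in Definition~\ref{def:type}. As in \cite{EP}, let $M^\alpha(B_1)$ be the set of probability measures on the unit ball with $\mu(B_r)\lesssim r^\alpha$.

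\begin{thm}\label{thm:general}
There is $\delta=\delta(n,m)>0$ with the following property. Let $P$ be elliptic of type $m$, let $0<\alpha\le n$, and let
\[
s>\frac n{2(n+1)}-\delta+\frac{n-\alpha}2 .
\]
Then $\lim_{t\to0}T_tf=f$ $\mu$-a.e. for all $f\in H^s(\R^n)$ and $\mu\in M^\alpha(B_1)$.
\end{thm}

For $\alpha$ close to $n$ this range contains exponents for which the Schr\"odinger equation has divergence sets of dimension larger than $\alpha$ \cite{LR}.

We do not compute $\delta$, since part of the proof is by compactness, and the exact value of $s_c(|\xi|^k)$ remains open. The symbols $\xi_1^k+W(\xi')$ with $k\ge3$ studied in \cite{ACP,EP} have degenerate Hessian and are not covered.

\subsection{Ideas of the proof}

The wave packets in Bourgain's example travel along a hyperplane of space-time. Their frequencies therefore lie on a level set $\{\partial_wP=a\}$. The lift of this set to the graph of $P$ is a \emph{shadow boundary}: it consists of the points where a parallel beam of light grazes the graph. For the paraboloid each shadow boundary lies in a hyperplane, so the interference pattern persists across the whole width of the packets. Flat shadow boundaries are exceptional, as in Blaschke's characterization of ellipsoids \cite{Bl}. A curved one decouples at a larger Lebesgue exponent, and we turn this into a power gain.

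Two other configurations could still saturate the estimate of Du and Zhang. In the first, the packets are not tangent to hyperplanes. We gain there by the projection theorem of Bourgain \cite{B10} and He \cite{He}. In the second, they are tangent to vertical hyperplanes, whose shadow boundaries are flat even for $|\xi|^k$. There we use that the maximal function selects a single time for each $x$.

Several tools are borrowed. The division into tangent and transverse packets goes back to Bourgain and Guth \cite{BG}. Lemma~\ref{lem:dec} is a form of refined decoupling \cite{GIOW}, in the weighted language of \cite{CIW,CLPY}. We iterate it in the manner of Pramanik and Seeger \cite{PS}; for the general theory of decoupling for several quadratic forms, see \cite{GOZZ}. Section~\ref{sec:tubes} uses branching functions as in \cite{KS}, and the Loomis--Whitney inequality at many scales as in \cite{G15}. Wang and Wu \cite{WW} combined refined decoupling with incidence estimates of sum-product type in the restriction problem.

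\subsection*{Outline of the paper}

\begin{itemize}
\item \emph{Section~\ref{sec:reductions}:} We reduce Theorem~\ref{thm:general} to an $L^2$ estimate and recall the estimate of Du and Zhang.
\item \emph{Section~\ref{sec:dec}:} We set up decoupling in weighted norms.
\item \emph{Section~\ref{sec:shadow}:} We show that shadow boundaries are curved and obtain a gain from it.
\item \emph{Section~\ref{sec:tubes}:} We count the points of a graph that lie in a tube.
\item \emph{Section~\ref{sec:proof}:} We prove the three theorems.
\item \emph{Section~\ref{sec:DZ}:} We verify the estimate of Du and Zhang for general elliptic phases.
\end{itemize}

\subsection*{Notations}

\begin{enumerate}[(a)]
\item We put $d=n+1$ and $e(z)=e^{2\pi iz}$. We write $|E|$ for Lebesgue measure or cardinality, and $v(E)=\int_Ev$.
\item Constants in $\lesssim$ and $\simeq$ may depend on $P$. We write $A\lessapprox B$ if $A\lesssim_\epsilon R^\epsilon B$ for all $\epsilon>0$.
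\item We set $\Gamma(\xi)=(\xi,P(\xi))$, and $\theta(\xi)\in S^n$ is the direction of $(-\nabla P(\xi),1)$. A frequency cube $\omega$ has center $\xi_\omega$, and $f_\omega=f\ind_\omega$.
\item A subspace of $\R^d$ is \emph{vertical} if it contains the $t$-axis. A set of lattice points, or of dyadic cubes of equal size, is a \emph{graph} if no two of its elements differ by a translation in $t$.
\item Fix a Schwartz function $\psi$ with $|\psi|\ge1$ on $[0,1]^d$ and $\supp\widehat\psi\subset B(0,1)$. Its translate and dilate adapted to a cube $q$ is $\psi_q$.
\end{enumerate}

\section{Preliminary reductions}\label{sec:reductions}

Let $\Omega\subset\{|\xi|\simeq1\}$ be a small dyadic cube of side $\simeq1$, and put
\[
Ef(x,t)=\int_\Omega f(\xi)\,e(x\cdot\xi+tP(\xi))\,d\xi.
\]
Our goal is the following estimate.

\begin{thm}\label{thm:main}
Let $P$ be elliptic of type $m$. There is $\delta=\delta(n,m)>0$ such that, if $X\subset[0,R)^d$ is the union of a graph of unit cubes, then
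\[
\int_X|Ef|^2\lesssim R^{n/d-2\delta}\|f\|_2^2 .
\]
\end{thm}

By Euler's identity, an elliptic symbol satisfies $P>0$ and $\nabla P\ne0$ away from the origin. We may therefore use Lemma~2.4 of \cite{EP}, which combines localization in time with linearization of the supremum. It gives convergence $\mu$-a.e., for $\mu\in M^\alpha(B_1)$ and $s>s_0+(n-\alpha)/2$, provided that $\|T_tf\|_{L^2(w)}\lesssim R^{s_0}\|f\|_2$ whenever $\supp\widehat f\subset\{|\xi|\simeq1\}$. The weights $w$ to be tested are bounded and supported on graphs of unit cubes in $B_R$. Hence Theorem~\ref{thm:main} implies Theorem~\ref{thm:general}. We may assume that $R$ is a large power of $4$.

Let $\cV$ be the class of functions $v\ge0$ on $\R^d$ such that
\begin{equation}\label{eq:frostman}
v(Q)\le s^n\quad\text{for every axis-parallel cube $Q$ of side } s\ge1 .
\end{equation}
It contains $\ind_X$, and it contains all averages of translates of its elements. Let $\cP$ be the class of phases $\Phi$ on $[-\frac12,\frac12]^n$ with
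\[
\Phi(0)=0,\quad\nabla\Phi(0)=0,\quad C_P^{-1}I\le D^2\Phi\le C_PI,\quad|D^3\Phi|\le C_P,
\]
and let $E_\Phi$ be the corresponding extension operator. Set $c_0=\frac{2n}{d(d+1)}$.

\begin{thm}[Du and Zhang]\label{thm:DZ}
Let $\Phi\in\cP$ and $0<\lambda\le1$. Suppose that $v\in\cV$ is supported in $\{0\le t<R\}$, and that $v(q)\le\lambda R^{n/2}$ for all cubes $q$ of side $R^{1/2}$. Then, uniformly in $\Phi$,
\[
\int|E_\Phi f|^2v^{2/d}\lessapprox\lambda^{c_0}R^{n/d}\|f\|_2^2 .
\]
\end{thm}

This is the weighted form of \cite[Theorem 1.6]{DZ} with $\alpha=n$. Since that theorem is stated for the paraboloid, we include a proof for $\cP$ in Section~\ref{sec:DZ}.

Suppose that $f$ is supported in a cube $\omega$ of side $\rho$. Define
\begin{gather*}
\Phi(y)=\rho^{-2}\big(P(\xi_\omega+\rho y)-P(\xi_\omega)-\rho y\cdot\nabla P(\xi_\omega)\big),\qquad
\tilde f(y)=\rho^{n/2}f(\xi_\omega+\rho y),\\
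\tilde v(x,t)=\rho^{-1}v\big(\rho^{-1}x-\rho^{-2}t\nabla P(\xi_\omega),\rho^{-2}t\big).
\end{gather*}
Then $\Phi\in\cP$, $\|\tilde f\|_2=\|f\|_2$, and
\begin{equation}\label{eq:rescale}
R^{-n/d}\int|Ef|^2v^{2/d}=(\rho^2R)^{-n/d}\int|E_\Phi\tilde f|^2\tilde v^{2/d}.
\end{equation}
For a cube $Q$ of side $s$ we have $\tilde v(Q)=\rho^{n+1}v(T)$, where $T$ is essentially a cylinder of radius $s/\rho$, length $s/\rho^2$ and direction $\theta(\xi_\omega)$. It is covered by $O(1/\rho)$ cubes of side $s/\rho$, so $\tilde v(Q)\lesssim s^n$ when $v\in\cV$ and $s\ge1$. Applying Theorem~\ref{thm:DZ} at scale $\rho^2R$ gives the following.

\begin{cor}\label{cor:DZ}
Let $\omega\subset\Omega$ be a dyadic cube of side $\rho\ge R^{-1/4}$, and let $v\in\cV$ be supported in a time interval of length $R$. Suppose that $v(T)\lesssim\lambda\rho^{-1}R^{n/2}$ for every cylinder $T$ of radius $R^{1/2}$, length $R^{1/2}/\rho$ and direction $\theta(\xi_\omega)$. Then
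\[
\int|Ef_\omega|^2v^{2/d}\lessapprox\lambda^{c_0}R^{n/d}\|f_\omega\|_2^2 .
\]
The hypothesis always holds with $\lambda=1$.
\end{cor}

\section{Decoupling with weights}\label{sec:dec}

For $r>1$ define
\[
\|F\|_{(r)}^2=\sup_{v\in\cV}\int|F|^2v^{1/r}.
\]
Each of these norms controls $\|F\|_{L^2(X)}$. We use the exponents
\[
r_1=\frac d2,\qquad r_0=\frac d2-\frac14,\qquad b=\frac1{r_0}-\frac1{r_1}>0 .
\]
Corollary~\ref{cor:DZ} is an estimate for the exponent $r_1$. The next lemma shows that decoupling at the smaller exponent $r_0$ produces a gain. In this section and the next, the functions $F$ have integrable, compactly supported Fourier transforms.

\begin{lem}\label{lem:small}
If $\widehat F$ is supported in a ball of radius $O(\ell)$, where $\ell\le1$, then $\|F\|_{(r_0)}^2\lesssim\ell^b\|F\|^2_{(r_1)}$.
\end{lem}

\begin{proof}
We have $|F|^2\lesssim|F|^2*\varphi$ for an even, rapidly decaying probability density $\varphi$ at scale $1/\ell$. By Jensen's inequality, $\int|F|^2v^{1/r_0}\lesssim\int|F|^2(v*\varphi)^{1/r_0}$. Now $v*\varphi\in\cV$, and $v*\varphi\lesssim\ell^{d}\ell^{-n}=\ell$ by \eqref{eq:frostman}.
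\end{proof}

Let $\gamma$ and $r$ be as in one of the following two cases:
\begin{equation}\label{eq:models}
\gamma(y)=(y,|y|^2),\ y\in\R^j,\ r\ge\frac{j+2}2;\qquad\qquad
\gamma(y)=(y,y^2,y^3),\ j=1,\ r\ge\frac65 .
\end{equation}
Put $p=2r/(r-1)$, so that $p\le2(j+2)/j$ or $p\le12$, respectively. Let $\tau$ run over a bounded family of dyadic cubes of side $1/K$, and let $\widehat{G}_\tau$ be supported within $O(K^{-\deg\gamma})$ of $\gamma(C\tau)$. The decoupling theorems of Bourgain and Demeter \cite{BD} and Bourgain, Demeter and Guth \cite{BDG} state that
\begin{equation}\label{eq:BD}
\Big\|\sum_\tau G_\tau\Big\|_p^2\lesssim_\epsilon K^\epsilon\sum_\tau\|G_\tau\|_p^2 .
\end{equation}

\begin{lem}\label{lem:dec}
Let $\gamma$ and $r$ be as in \eqref{eq:models}, and let $A$ be an affine map from $\R^d$ to the target space of $\gamma$. Let $\tau$ run over a bounded family of dyadic cubes of a common side $\simeq\ell\le1$. If $A(\supp\widehat F_\tau)$ lies within $O(\ell^{\deg\gamma})$ of $\gamma(C\tau)$, then, uniformly in $A$,
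\[
\Big\|\sum_\tau F_\tau\Big\|_{(r)}^2\lesssim_\epsilon\ell^{-\epsilon}\sum_\tau\|F_\tau\|_{(r)}^2 .
\]
The same holds if $\cV$ is replaced by any class closed under averages of translates.
\end{lem}

\begin{proof}
Fix a large integer $J$. After grouping $O_J(1)$ cubes together, we may assume that their side is $K^{-J}$ with $K$ dyadic. For a dyadic cube $\tau$ of side $K^{-i}$, $0\le i\le J$, let $F_\tau$ be the sum of the given functions over the cubes inside $\tau$. If $y_\tau$ is its center, there is a linear map $L_\tau$ with
\[
\gamma(y_\tau+K^{-i}y)=\gamma(y_\tau)+L_\tau\gamma(y),\qquad\|L_\tau^{-1}\|\lesssim K^{i\deg\gamma}.
\]
Put $B_\tau=(L_\tau^{-1}A_0)^T$, where $A_0$ is the linear part of $A$.

Let $\chi$ be a Schwartz function with Fourier support in the unit ball and $\|\chi\|_p=1$, and let $U$ be a random vector with density $|\chi|^p$. Let $\mu_\tau$ be the law of $K^3B_\tau U$. Let $\nu_\tau$ be the convolution of these measures over $\tau$ and its ancestors.

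Fix $z\in\R^d$. As $\tau'$ runs over the children of $\tau$, the functions $u\mapsto\chi(K^{-3}u)F_{\tau'}(z+B_\tau u)$ satisfy the hypothesis of \eqref{eq:BD}, up to a common modulation. Hence
\[
\|F_\tau(z+\cdot)\|^2_{L^p(\mu_\tau)}\lesssim_\epsilon K^\epsilon\sum_{\tau'}\|F_{\tau'}(z+\cdot)\|^2_{L^p(\mu_\tau)}.
\]
By Minkowski's inequality this remains true with $\nu_\tau$ in place of $\mu_\tau$. For $v\in\cV$ set
\[
I_\tau=\int\Big(\int v(z+u)\,d\nu_\tau(u)\Big)^{1/r}\|F_\tau(z+\cdot)\|^2_{L^p(\nu_\tau)}\,dz .
\]
Since $1/r+2/p=1$, H\"older's inequality shows that such an integral can only increase when the measure is convolved with another probability measure. Therefore
\begin{equation}\label{eq:iterate}
\int|F_\tau|^2v^{1/r}\le I_\tau\lesssim_\epsilon K^\epsilon\sum_{\tau'}I_{\tau'}.
\end{equation}

Finally, let $\tau$ have side $K^{-J}$. The function $u\mapsto F_\tau(z+B_\tau u)$ has Fourier support in a ball of radius $O(1)$, so with $M=j+3$,
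\[
|F_\tau(z+B_\tau u)|^2\lesssim(1+|u|)^M\int|F_\tau(z+B_\tau u')|^2(1+|u'|)^{-M}du' .
\]
For an ancestor $\tau^*$ we have $B_{\tau^*}=B_\tau(L_{\tau^*}^{-1}L_\tau)^T$ and $\|L_{\tau^*}^{-1}L_\tau\|\lesssim1$. Thus $\nu_\tau$ is the law of $K^3B_\tau U'$, where each moment of $U'$ is $O_J(1)$. By Fubini's theorem and Jensen's inequality,
\[
I_\tau\lesssim_JK^{3M}\int|F_\tau|^2\,\tilde v^{1/r},
\]
where $\tilde v$ is an average of translates of $v$. Iterating \eqref{eq:iterate} proves the lemma with the constant $\ell^{-\epsilon-3M/J}$, and $J$ is arbitrary.
\end{proof}

\section{Shadow boundaries and their curvature}\label{sec:shadow}

\subsection{Symbols of finite type}

For $w\in S^{n-1}$ put $\phi=\partial_wP$. Since $\nabla\phi=D^2P\,w\neq0$, the level sets of $\phi$ are smooth. We measure the failure of their images under $\Gamma$ to be flat by a function $g(\xi,w)$.

\begin{itemize}
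\item If $n=2$, let $Z=\partial_2\phi\,\partial_1-\partial_1\phi\,\partial_2$ and $g=\det(Z\Gamma,Z^2\Gamma,Z^3\Gamma)$.
\item If $n\ge3$, let $\Pi=|\nabla\phi|^2I-\nabla\phi\,\nabla\phi^T$, $S_1=\Pi\,D^2P\,\Pi$ and $S_2=\Pi\,D^2\phi\,\Pi$. Using the Hilbert--Schmidt product, let $g=|S_1|^2|S_2|^2-\langle S_1,S_2\rangle^2$.
\end{itemize}
In the first case $g$ vanishes where the torsion does. In the second it vanishes where $D^2\phi$ is a multiple of $D^2P$ on $(\nabla\phi)^\perp$. In both cases $g$ is homogeneous in $\xi$.

\begin{defin}\label{def:type}
An elliptic symbol has \emph{type $m$} if for all $\xi\ne0$ and $w\in S^{n-1}$ some $\xi$-derivative of $g$ of order at most $m$ is nonzero at $(\xi,w)$.
\end{defin}

\begin{prop}\label{prop:type}
An analytic elliptic symbol that is not a quadratic form has finite type. The symbols $|\xi|^k$ with $k>1$, $k\ne2$, have type bounded independently of $k$.
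\end{prop}

\begin{proof}
By analyticity, homogeneity and compactness, it is enough to show that $P$ is quadratic if $g(\cdot,w)\equiv0$ for some $w$. The function $P$ is $C^1$, strictly convex and superlinear on $\R^n$, so $\nabla P$ is a homeomorphism of $\R^n$. Hence $\Sigma=\{\phi=1\}$ is a closed, connected, unbounded hypersurface that misses the origin.

We claim that $\Gamma(\Sigma)$ lies in a hyperplane. Its normal space is spanned by $\mathbf n_1=(-\nabla P,1)$ and $\mathbf n_2=(\nabla\phi,0)$. The corresponding second fundamental forms are the restrictions of $D^2P$ and $-D^2\phi$. If $n=2$, the curve has nonzero curvature and zero torsion, so it is planar.

If $n\ge3$, there is a normal field $\mathbf n=\mathbf n_2+\lambda\mathbf n_1$ whose second fundamental form vanishes. In a local parametrization $\zeta$ we then have $\partial_i\mathbf n\cdot\partial_j\zeta=0$, so $\partial_i\mathbf n=a_i\mathbf n+b_i\mathbf n_1$. Differentiating $\mathbf n\cdot\partial_{jl}\zeta=0$ gives
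\[
\mathbf n\cdot\partial_{ijl}\zeta=-b_iH_{jl},\qquad H_{jl}=\mathbf n_1\cdot\partial_{jl}\zeta .
\]
Thus $b_iH_{jl}=b_jH_{il}$. The matrix $H$ is invertible and has at least two rows, so all $b_i$ vanish. Hence $\mathbf n$ has constant direction, and the claim follows.

Since $\Sigma$ is unbounded and $P\simeq|\xi|^k$, the symbol cannot agree with an affine function on $\Sigma$. So the equation of the hyperplane involves only $\xi$. It follows that $\Sigma=\{\Lambda=1\}$ for a linear form $\Lambda$, and $\phi=\Lambda^{k-1}$ on $\{\Lambda>0\}$ by homogeneity. But $\nabla\phi$ is finite and nonzero at the nonzero points of $\{\Lambda=0\}$. This forces $k=2$, and then $\phi=\Lambda$ everywhere. The function $P-\Lambda^2/(2\Lambda(w))$ is invariant under translation by $w$, so it is smooth at the origin. Being homogeneous of degree $2$, it is a quadratic form.

For $P=|\xi|^k$, the function $g(\cdot,w)$ is a power of $|\xi|$ times a polynomial whose degree is bounded independently of $k$. If $k\ne2$, we have just seen that this polynomial is not zero. Its order of vanishing at any point is at most its degree.
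\end{proof}

\subsection{Decoupling near a shadow boundary}

Let $\rho$ be small, and let $\cA$ be a family of dyadic cubes $\omega\subset\Omega$ of side $\rho$ such that
\begin{equation}\label{eq:shadow}
|\partial_wP-a|\lesssim\rho\quad\text{on the cubes of }\cA,
\end{equation}
for some $w\in S^{n-1}$ and $a\in\R$. This says that the directions $\theta(\xi_\omega)$ lie within $O(\rho)$ of the hyperplane $(w,a)^\perp$. Every hyperplane that passes close to some $\theta(\xi)$ has this form with $|a|\lesssim1$.

Let $\widehat F_\omega$ be supported within $O(\rho^2)$ of $\Gamma(\omega)$, and write $F_\cB=\sum_{\omega\in\cB}F_\omega$ for $\cB\subset\cA$. The diameter of $\cB$ means the diameter of its set of centers.

\begin{lem}\label{lem:shadow}
Assume \eqref{eq:shadow}. Then
\begin{equation}\label{eq:cylinder}
\|F_\cA\|_{(r_1)}^2\lesssim_\epsilon\rho^{-\epsilon}\sum_{\omega\in\cA}\|F_\omega\|_{(r_1)}^2 .
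\end{equation}
Let $\eta=b/(32n)$ and $\rho\le\sigma\le1$. Suppose in addition that one of the following conditions holds at all the centers $\xi_\omega$:
\begin{enumerate}[(i)]
\item $|g(\cdot,w)|\gtrsim\sigma^\eta$;
\item $|G|\lesssim\sigma$ and $|\nabla G_1\wedge\nabla G_2|\gtrsim\sigma^\eta$, for a map $G=(G_1,G_2)$ with $\|G\|_{C^2(\Omega)}\lesssim1$.
\end{enumerate}
Then
\begin{equation}\label{eq:gain}
\|F_\cA\|_{(r_0)}^2\lesssim_\epsilon\rho^{-\epsilon}\sigma^{b/8}\sum_{\omega\in\cA}\|F_\omega\|_{(r_1)}^2 .
\end{equation}
\end{lem}

\begin{proof}
Let $\cB\subset\cA$ have diameter at most $\ell$, where $\rho\le\ell\ll1$, and let $\xi_0$ be one of its centers. Put
\[
H(y)=\tfrac12\,y^TD^2P(\xi_0)y,\qquad A_1(\xi,\tau)=\tau-P(\xi_0)-\nabla P(\xi_0)\cdot(\xi-\xi_0).
\]
On the Fourier support of $F_\cB$ we have $A_1=H(\xi-\xi_0)+O(\ell^3+\rho^2)$. In each use of Lemma~\ref{lem:dec} below, the cubes $\omega$ are grouped according to the position of their centers.

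$\bullet$ \emph{Proof of \eqref{eq:cylinder}.} Write $\xi-\xi_0=y+sw$ with $y\perp\nabla\phi(\xi_0)$. Then $y$ and $w$ are orthogonal with respect to $H$, and \eqref{eq:shadow} gives $s=O(\ell^2+\rho)$. Hence
\[
A_1=H(y)+O(\ell^3+\rho^2).
\]
Lemma~\ref{lem:dec}, with $j=n-1$, decouples $\cB$ in $\|\cdot\|_{(r_1)}$ into families of diameter $O(\ell^{3/2}+\rho)$. Use the triangle inequality to pass to $\ell=\rho^\epsilon$, and then repeat this step $O_\epsilon(1)$ times.

$\bullet$ \emph{Proof of \eqref{eq:gain}.} Let $L=C\sigma^{-\eta}$ with $C$ large, and suppose that $\sigma^{1/4}\le\ell\le L^{-4}$. In particular $\rho\le\sigma\le\ell^4$. We claim that $\cB$ decouples in $\|\cdot\|_{(r_0)}$, with constant $C_\epsilon\rho^{-\epsilon}$, into families of diameter $O(\ell^{5/4})$.

Assume (ii), and let $y$ be the projection of $\xi-\xi_0$ onto $\ker DG(\xi_0)$. Since $DG(\xi_0)(\xi-\xi_0)=O(\ell^2)$, we get $\xi-\xi_0=y+O(L\ell^2)$. If $n=2$, then $y=0$ and the claim is trivial. Otherwise $A_1=H(y)+O(L\ell^3)$ and $L\ell^3\le\ell^{5/2}$, so Lemma~\ref{lem:dec} applies with $j=n-2$.

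Assume (i) and $n=2$. The cubes of $\cB$ lie within $O(\rho)$ of the flow line of $Z$ through $\xi_0$, at times $|s|\lesssim\ell$. Along this line
\[
\Gamma=\sum_{i=0}^3\frac{s^i}{i!}\,Z^i\Gamma(\xi_0)+O(\ell^4).
\]
By (i), an affine map whose linear part has norm $O(L)$ sends the Fourier supports to $(s,s^2,s^3)+O(L\ell^4)$. Since $L\ell^4\le(\ell^{5/4})^3$ and $r_0=5/4>6/5$, Lemma~\ref{lem:dec} gives the claim.

Assume (i) and $n\ge3$. Take $y$ as in the proof of \eqref{eq:cylinder}, so that $\xi-\xi_0=y+O(\ell^2)$. By \eqref{eq:shadow}, the affine function $A_2=\nabla\phi(\xi_0)\cdot(\xi-\xi_0)$ equals $-\frac12y^TD^2\phi(\xi_0)y+O(\ell^3)$. We diagonalize the two forms simultaneously:
\[
A_1=\sum_{i=1}^{n-1}y_i^2+O(\ell^3),\qquad A_2=\sum_{i=1}^{n-1}\lambda_iy_i^2+O(\ell^3),\qquad\lambda_1\le\dots\le\lambda_{n-1}.
\]
Condition (i) gives $\lambda_{n-1}-\lambda_1\gtrsim L^{-1/2}$. Apply Lemma~\ref{lem:dec} to $A_2-\lambda_1A_1$ and the $n-2$ variables $(\lambda_i-\lambda_1)^{1/2}y_i$, $i\ge2$, with cubes of side $\simeq\ell^{3/2}$. This confines $y_{n-1}$ to intervals of length $O(L^{1/4}\ell^{3/2})=O(\ell^{5/4})$. On each of them $y_{n-1}^2$ equals an affine function up to $O(\ell^{5/2})$. Subtract that function from $A_1$ and apply Lemma~\ref{lem:dec} again, now in the variables $y_1,\dots,y_{n-2}$ and with cubes of side $\simeq\ell^{5/4}$. Both steps are allowed because $r_0\ge n/2$. The claim is proved.

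Now split $\cA$ into $O(L^{4n})$ families of diameter at most $L^{-4}$, at the cost of a factor $L^{4n}$. A bounded number of applications of the claim brings the diameter below $\sigma^{1/4}$. Lemma~\ref{lem:small} then replaces $r_0$ by $r_1$ and gains $\sigma^{b/4}$. We finish with \eqref{eq:cylinder}, noting that $L^{4n}\sigma^{b/4}\simeq\sigma^{b/8}$.
\end{proof}

\begin{prop}\label{prop:gain}
Let $P$ be elliptic of type $m$, and assume \eqref{eq:shadow}.
\begin{enumerate}[(a)]
\item There is $\eta_1=\eta_1(n,m)\in(0,1)$ such that, if $|a|\ge\rho^{\eta_1}$, then
\[
\|F_\cA\|_{(r_0)}^2\lesssim\rho^{\eta_1}\sum_{\omega\in\cA}\|F_\omega\|^2_{(r_1)}.
\]
\item If the directions $\theta(\xi_\omega)$ lie within $\sigma$ of a subspace $V$ of dimension $n-1$, where $\rho\le\sigma\ll1$, then \eqref{eq:gain} holds.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Put $\sigma_{-1}=\rho$ and $\sigma_i=\sigma_{i-1}^{\eta/2}$, and define $\eta_1$ by $\rho^{\eta_1}=\sigma_m^{b/16}$. For $\omega\in\cA$, let $i$ be the least order of a derivative of $g(\cdot,w)$ whose modulus at $\xi_\omega$ is at least $\sigma_i$. Since $P$ has type $m$ and $\rho$ is small, $i\le m$. We sort the cubes into $O(1)$ families according to this derivative.

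If $i=0$, condition (i) holds with $\sigma=\rho$. If $i\ge1$, some derivative $h$ of $g$ of order $i-1$ satisfies $|h|<\sigma_{i-1}$ and $|\nabla h|\ge\sigma_i$ at the centers. Both $\phi$ and $h$ are homogeneous, and $|\phi|\gtrsim|a|\ge\sigma_i$. By Euler's identity,
\[
|\nabla\phi\wedge\nabla h|\gtrsim\big|(\xi\cdot\nabla\phi)\nabla h-(\xi\cdot\nabla h)\nabla\phi\big|
\ge(k-1)|\phi||\nabla h|-C|h|\gtrsim\sigma_i^2=\sigma_{i-1}^\eta .
\]
So (ii) holds for $G=(\phi-a,h)$ and $\sigma=\sigma_{i-1}$. In every case \eqref{eq:gain} gives a factor at most $\rho^{-\epsilon}\sigma_m^{b/8}=\rho^{2\eta_1-\epsilon}$.

(b) Let $G(\xi)$ be the projection of $(-\nabla P(\xi),1)$ onto $V^\perp$. A unit vector $(w',a')\in V^\perp$ satisfies $|a'-w'\cdot\nabla P|\lesssim\sigma$ at the centers. Hence $|w'|\gtrsim1$ and $|D^2P\,w'|\gtrsim1$. Thus $|\nabla G_1\wedge\nabla G_2|\gtrsim1$, and (ii) holds.
\end{proof}

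\section{The points of a graph in a tube}\label{sec:tubes}

This section does not involve $P$. A \emph{tube} of direction $\theta\in S^n$ is the $1$-neighborhood of a line parallel to $\theta$. A \emph{$j$-slab of width $\rho$} is a set $\{\theta\in S^n:\dist(\theta,V)\le\rho\}$, where $V$ is a subspace of dimension $j$. Given a dyadic number $N$, a family of slabs is \emph{$(\kappa,c)$-thin} if its widths $\rho_i$ are dyadic and satisfy
\[
\rho_i\ge N^{-1/2},\qquad\sum_i\rho_i^\kappa\le N^{-c}.
\]

\begin{prop}\label{prop:tubes}
For each $\kappa\in(0,1)$ there is $c=c(n,\kappa)\in(0,1)$ such that the following holds for all large $N$ and all graphs $Y\subset\Z^d\cap[0,N)^d$.
\begin{enumerate}[(a)]
\item Each $q\in Y$ can be given a $(\kappa,c)$-thin family of $n$-slabs, with union $\cN(q)$, so that every tube $T$ of direction $\theta$ satisfies
\[
|\{q\in Y\cap T:\theta\notin\cN(q)\}|\le N^{n/d-c}.
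\]
\item Let $V(q)$, $q\in Y$, be vertical hyperplanes. Each $q$ can be given a $(\kappa,c)$-thin family of $(n-1)$-slabs, with union $\cN(q)$, so that every tube $T$ of direction $\theta$ satisfies
\[
|\{q\in Y\cap T:\theta\notin\cN(q),\ \dist(\theta,V(q))\le N^{-1/2}\}|\le N^{1-c}.
\]
\end{enumerate}
\end{prop}

We use the case of projections onto hyperplanes in \cite[Theorem 1]{He}. Here $|A|_\Delta$ is the covering number of $A$ by balls of radius $\Delta$.

\begin{thm}[He's projection theorem]\label{thm:He}
Given $0<\alpha<d$ and $\kappa>0$, the following holds if $\epsilon_0>0$, and then $\Delta>0$, are small enough. Let $A\subset B(0,1)\subset\R^d$, and let $\mu$ be a probability measure on $S^n$. Suppose that for all $\rho\ge\Delta$, all balls $B$ of radius $\rho$ and all $n$-slabs $S$ of width $\rho$,
\[
|A|_\Delta\ge\Delta^{-\alpha+\epsilon_0},\qquad|A\cap B|_\Delta\le\Delta^{-\epsilon_0}\rho^\kappa|A|_\Delta,\qquad\mu(S)\le\Delta^{-\epsilon_0}\rho^\kappa .
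\]
Then, for $\theta$ outside a set of $\mu$-measure at most $\Delta^{\epsilon_0}$, every $A'\subset A$ with $|A'|_\Delta\ge\Delta^{\epsilon_0}|A|_\Delta$ satisfies $|\pi_{\theta^\perp}A'|_\Delta\ge\Delta^{-n\alpha/d-\epsilon_0}$.
\end{thm}

\subsection{The branching function and the scales}

Let $N_0=2^{\lceil\sqrt{\log N}\rceil}$. A cube is \emph{occupied} if it meets $Y$. Call $Y$ \emph{uniform} if, for every $i$, all occupied dyadic cubes of side $N_0^i$ contain the same number of occupied dyadic cubes of side $N_0^{i-1}$. By pigeonholing from the smallest scale upwards, every $Y$ has a uniform subset of size $N^{-o(1)}|Y|$.

It suffices to prove that every uniform graph has a subset, of at least half its size, for which the conclusion holds. Indeed, any graph is then a union of $N^{o(1)}$ such subsets, and the proposition follows with $c/2$.

Suppose that this statement fails. Then there is a sequence of uniform graphs, with $N\to\infty$, for which it fails with constants $c\to0$. We will prove it along a subsequence with a fixed $c>0$, which is a contradiction.

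Pass to a subsequence along which occupied dyadic cubes of side $N^{s+o(1)}$ contain $N^{\beta(s)+o(1)}$ points of $Y$, for all $s\in[0,1]$. The function $\beta$ is non-decreasing and $d$-Lipschitz. Since $Y$ is a graph,
\[
0\le\beta(s)\le ns .
\]

We will choose a small $\epsilon_1>0$, then $\epsilon\ll\kappa\epsilon_1$, and then a large integer $J$. All three depend on $\beta$ but not on $N$. Put $K=N^{1/J}$. Choose powers $R_j=K^{j+o(1)}$ of $N_0$, with $R_0=1$ and $R_J\ge N$. The occupied dyadic cubes of side $R_j$ form \emph{level $j$}. We identify the children of a cube $Q$ of level $j$ with a set $A_Q\subset\Z^d\cap[0,R_j/R_{j-1})^d$. Then
\[
|A_Q|=K^{\alpha_j+o(1)},\qquad\text{where }\alpha_j=J\int_{I_j}\beta'\ \text{ and }\ I_j=\Big[\frac{j-1}J,\frac jJ\Big].
\]

Let $\Theta$ be a $K^{-2}$-net of $S^n$, and let $\nu_1,\dots,\nu_J\ge0$ be exponents to be chosen. A point of $A_Q$ is \emph{$\theta$-heavy} if more than $K^{\nu_j}$ points of $A_Q$ lie within $10d$ of the line through it with direction $\theta$. Let $A_{Q,\theta}$ be the set of $\theta$-heavy points, and put
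\[
\cE(Q)=\{\theta\in\Theta:|A_{Q,\theta}|\ge K^{-\epsilon}|A_Q|\},\qquad\cE(q)=\bigcup_{Q\ni q}\cE(Q).
\]

\begin{lem}\label{lem:count}
There is $Y'\subset Y$ with $|Y'|\ge|Y|/2$ and the following property. If the direction of a tube $T$ is within $K^{-2}$ of $\theta\in\Theta$, then
\begin{equation}\label{eq:count}
|\{q\in Y'\cap T:\theta\notin\cE(q)\}|\le K^{\nu_1+\dots+\nu_J+2d/\epsilon+o(1)} .
\end{equation}
\end{lem}

\begin{proof}
Choose $q\in Y$ uniformly at random, and let $Q_j$ be its cube of level $j$. Say that $j$ is bad for $(q,\theta)$ if $\theta\notin\cE(Q_j)$ and $Q_{j-1}$ is $\theta$-heavy. Given $Q_j$, the child $Q_{j-1}$ is uniformly distributed, so this event has conditional probability at most $K^{-\epsilon}$. The probability that some $\theta\in\Theta$ has more than $2d/\epsilon$ bad levels is therefore $O(2^JK^{2n-2d})=o(1)$. Let $Y'$ consist of the other points.

Sort the points in \eqref{eq:count} into at most $2^J$ classes according to their bad levels, and consider the tree of ancestors of one class. At a bad level each cube has at most $K^{1+o(1)}$ children that meet $T$. At any other level one of these children is not heavy, so there are at most $K^{\nu_j}$ of them.
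\end{proof}

\subsection{The exceptional directions}

Call a nonempty subset of $\Theta$ \emph{$l$-spread} if each $l$-slab of dyadic width $\rho\ge K^{-2}$ contains at most a fraction $K^\epsilon\rho^\kappa$ of it. A set with no $l$-spread subset is covered by $l$-slabs of dyadic widths $\rho_i\ge K^{-2}$ with
\begin{equation}\label{eq:cover}
\sum_i\rho_i^\kappa\lesssim K^{-\epsilon}\log K .
\end{equation}
To see this, repeatedly remove a slab that contains more than a fraction $K^\epsilon\rho_i^\kappa$ of what is left. These fractions add up to at most $1+\log|\Theta|$.

\begin{lem}\label{lem:LW}
Let $Q$ have level $j$, and let $V$ be a subspace of dimension $l\in\{n,d\}$. Suppose that the $1$-neighborhood of each translate of $V$ contains at most $K^{a+o(1)}$ points of $A_Q$, and that $\nu_j\ge a/l+\epsilon_1$. Then $\{\theta\in\cE(Q):\dist(\theta,V)\le2K^{-2}\}$ has no $(l-1)$-spread subset.
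\end{lem}

\begin{proof}
Otherwise, sample $\theta_1,\dots,\theta_l$ independently from such a subset, and put $A'=\bigcap_iA_{Q,\theta_i}$. By Jensen's inequality, the expectation of $|A'|$ is at least $K^{-d\epsilon}|A_Q|$. Take $\rho\simeq K^{-(d+2)\epsilon/\kappa}$. The probability that some $\theta_i$ lies within $\rho$ of the span of the others is $O(K^{-(d+1)\epsilon})$. So there is a sample with
\[
|\theta_1\wedge\dots\wedge\theta_l|\ge\rho^d,\qquad|A'|\gtrsim K^{-d\epsilon}|A_Q| .
\]

Cut $\R^d$ into layers $S$ of thickness $1$ parallel to $V$, with a single layer if $l=d$. Let $S^*$ be the $20d$-neighborhood of $S$. For some layer, $M=|A_Q\cap S^*|$ is positive and $|A'\cap S|\gtrsim K^{-d\epsilon}M$.

Among the lines of direction $\theta_i$ through $A'\cap S$, choose a maximal $1$-separated family. Their $10d$-neighborhoods have bounded overlap, and each contains more than $K^{\nu_j}$ points of $A_Q\cap S^*$. Hence $A'\cap S$ is covered by $O(MK^{-\nu_j})$ tubes of direction $\theta_i$. Project onto $V$ and send the projected directions to the coordinate axes. The Loomis--Whitney inequality gives
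\[
(K^{-d\epsilon}M)^{l-1}\lesssim\rho^{-O(1)}(MK^{-\nu_j})^l .
\]
Thus $l\nu_j\le a+O(\epsilon/\kappa)$, which is false because $\epsilon\ll\kappa\epsilon_1$.
\end{proof}

\begin{lem}\label{lem:He}
Let $\kappa\le\alpha<d$, and let $\epsilon_0$ be as in Theorem~\ref{thm:He}. Suppose that
\begin{equation}\label{eq:good}
J\int_{I_j}|\beta'-\alpha|\le\epsilon_0/4,
\end{equation}
that $\nu_j=\alpha_j/d-\epsilon_0/2$, and that $\epsilon\le\epsilon_0/2$. If $Q$ has level $j$, then $\cE(Q)$ has no $n$-spread subset.
\end{lem}

\begin{proof}
Otherwise, let $\mu$ be the uniform measure on such a subset. Rescale $A_Q$ into the unit ball by a factor $\Delta=K^{-1+o(1)}$. By \eqref{eq:good} we have $|\alpha_j-\alpha|\le\epsilon_0/4$, and a ball of radius $\rho\ge\Delta$ contains at most a fraction $K^{\epsilon_0/4+o(1)}\rho^\alpha$ of this set. So Theorem~\ref{thm:He} applies. For some $\theta\in\cE(Q)$, at least $K^{n\alpha/d+\epsilon_0-o(1)}$ tubes of direction $\theta$ are needed to cover $A_{Q,\theta}$. But by heaviness, as in the previous proof, it is covered by $O(|A_Q|K^{-\nu_j})\le K^{n\alpha/d+3\epsilon_0/4+o(1)}$ of them.
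\end{proof}

\subsection{Proof of Proposition~\ref{prop:tubes}}

Suppose that the $\nu_j$ are chosen so that the lemmas above exclude spread subsets at every level. In part (a) we cover $\cE(q)$ by $n$-slabs as in \eqref{eq:cover}. In part (b) we cover the part of $\cE(q)$ within $2K^{-2}$ of $V(q)$ by $(n-1)$-slabs. Doubling the widths gives a $(\kappa,\epsilon/(2J))$-thin family, with union $\cN(q)$. Every point of $Y'$ counted in the proposition is then counted in \eqref{eq:count}. Since $2d/(\epsilon J)$ is as small as we like, it remains to make $J^{-1}\sum\nu_j$ smaller than $n/d$ in (a), and smaller than $1$ in (b), by an amount independent of $J$.

\smallskip
\emph{Part (a).} Lemma~\ref{lem:LW} with $V=\R^d$ allows $\nu_j=\alpha_j/d+\epsilon_1$ at any level. This choice gives $J^{-1}\sum\nu_j=\beta(1)/d+\epsilon_1$. There are three cases.

$\bullet$ \emph{Case 1: $\beta(1)<n$.} It is enough to take $\epsilon_1$ small.

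$\bullet$ \emph{Case 2: $0<\beta'<d$ on a set of positive measure.} Choose $\alpha\in(0,d)$ in the essential range of $\beta'$. Decreasing $\kappa$ only strengthens the conclusion, so assume $\kappa\le\alpha$. Take $\epsilon_0\ll\alpha$ from Theorem~\ref{thm:He}. The set $\{|\beta'-\alpha|<\epsilon_0/8\}$ has measure $2p>0$. By Lebesgue's differentiation theorem, \eqref{eq:good} holds for at least $pJ$ levels when $J$ is large. At these levels we use Lemma~\ref{lem:He}. Then $J^{-1}\sum\nu_j\le n/d+\epsilon_1-p\epsilon_0/2$.

$\bullet$ \emph{Case 3: $\beta(1)=n$ and $\beta'\in\{0,d\}$ a.e.} Since $n<d$, there is $s\in(0,1)$ with $\beta'(s)=0$. Note that $\beta(s)\le ns<\beta(1)$. We claim that for some $0<h<(1-s)/2$,
\begin{equation}\label{eq:jump}
\beta(s+h)<\beta(s+2h)<\beta(s)+\kappa h/4 .
\end{equation}
Let $[s,s+2h_0]$ be the largest interval starting at $s$ on which $\beta$ is constant. If $h_0>0$, take $h$ slightly larger than $h_0$. If $h_0=0$, the second inequality holds for all small $h$, and the first holds for some arbitrarily small $h$. This proves the claim. By continuity we may assume that $s$ and $h$ in \eqref{eq:jump} are rational, and we take $J$ to be a multiple of their denominators.

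Let $Q$ be the cube of level $(s+2h)J$ that contains $q$. It has at most $N^{\kappa h/4}$ descendants of level $sJ$. For each of them pick a point $q'$ in it, and add to the family of $q$ an $n$-slab of width $\simeq N^{-h/2}$ around a hyperplane containing $q'-q$. The family remains thin, with a smaller $c$. If a tube contains $q$ and a point of $Y\cap Q$ at distance at least $N^{s+h}$ from $q$, then its direction now belongs to $\cN(q)$.

Consequently, the counted points of a tube inside $Q$ form a set of diameter at most $N^{s+h}$. In the proof of Lemma~\ref{lem:count}, the levels $(s+h)J<j\le(s+2h)J$ then contribute only $N^{o(1)}$. We may drop their exponents from \eqref{eq:count}, which saves at least $(\beta(s+2h)-\beta(s+h))/d>0$.

\smallskip
\emph{Part (b).} We use Lemma~\ref{lem:LW} with $V=V(q)$ and $l=n$.

Suppose first that $\beta(s)<ns$ for some $s$. We may take $s$ rational and $sJ$ an integer. The lemma always allows $a=\alpha_j$ and $a=n$. Put $\nu_j=\alpha_j/n+\epsilon_1$ for $j\le sJ$, and $\nu_j=1+\epsilon_1$ otherwise. Then $J^{-1}\sum\nu_j=1-(s-\beta(s)/n)+\epsilon_1$.

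Suppose now that $\beta(s)=ns$ for all $s$. A cube of level $j-1$ contains $R_{j-1}^nN^{-o(1)}$ points of the graph $Y$. So each vertical column of such cubes has only $N^{o(1)}$ occupied ones. The $1$-neighborhood of a translate of a vertical hyperplane therefore contains at most $K^{n-1+o(1)}$ points of $A_Q$. We may take $\nu_j=(n-1)/n+\epsilon_1$ for all $j$. \qed

\section{Sobolev exponents for convergence}\label{sec:proof}

Put $N=R^{1/2}$. In this section $q$ denotes a dyadic cube of side $N$ in $[0,R)^d$, which we also regard as a point of $\Z^d\cap[0,N)^d$. We first show how to add up the local norms.

\begin{lem}\label{lem:sum}
Let $Y$ be a graph of cubes $q$, and let $\omega\subset\Omega$ be a dyadic cube of side $\rho\ge N^{-1/2}$. Suppose that every cylinder of radius $N$, length $N/\rho$ and direction $\theta(\xi_\omega)$ meets $O(\lambda/\rho)$ cubes of $Y$. Then
\[
\sum_{q\in Y}\|\psi_qEf_\omega\|_{(r_1)}^2\lessapprox\lambda^{c_0}R^{n/d}\|f_\omega\|_2^2 .
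\]
The hypothesis always holds with $\lambda=1$.
\end{lem}

\begin{proof}
Given weights $v_q\in\cV$, put $v^{(j)}=\sum_{q\in Y}v_q\ind_{q+Nj}$ for $j\in\Z^d$. By the decay of $\psi$,
\begin{equation}\label{eq:glue}
\sum_{q\in Y}\int|\psi_qEf_\omega|^2v_q^{2/d}\lesssim\sum_j(1+|j|)^{-d-1}\int|Ef_\omega|^2(v^{(j)})^{2/d}.
\end{equation}
Each $v^{(j)}$ satisfies \eqref{eq:frostman} up to a constant. For $s\le N$ this is because $v_q\in\cV$, and for $s\ge N$ it is because $Y$ is a graph. Corollary~\ref{cor:DZ} now applies to each term.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Suppose first that the cubes $q$ that meet $X$ form a graph $Y$. We will find $\delta_1=\delta_1(n,m)>0$ such that
\begin{equation}\label{eq:goal}
\int_X|Ef|^2\lessapprox R^{n/d-\delta_1}\|f\|_2^2 .
\end{equation}
Let $\eta_1$ be as in Proposition~\ref{prop:gain}. With the constants of Proposition~\ref{prop:tubes}, set
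\[
c_1=c(n,b/16),\qquad\kappa=c_0c_1\eta_1/4,\qquad c_2=c(n,\kappa).
\]
These depend only on $n$ and $m$.

Apply Proposition~\ref{prop:tubes}(a) to $Y$ with this $\kappa$, and discard the slabs that contain no $\theta(\xi)$ with $\xi\in\Omega$. Consider a remaining slab, of width $\rho$ around $(w,a)^\perp$. Call it \emph{oblique} if $|a|\ge\rho^{\eta_1}$, and \emph{nearly vertical} otherwise. Put $\varrho=\rho$ in the first case, and let $\varrho\simeq\rho^{\eta_1}$ be dyadic in the second. Assign to the slab the family $\cA$ of dyadic cubes of side $\varrho$ that contain some $\xi\in\Omega$ with $\theta(\xi)$ in the slab. Then \eqref{eq:shadow} holds at scale $\varrho$, and in the nearly vertical case it holds with $a=0$. Since $1/N\lesssim\varrho^2$, the results of Section~\ref{sec:shadow} apply to $F_\omega=\psi_qEf_\omega$.

For fixed $q$, list these families by decreasing $\varrho$ and delete each cube contained in an earlier one. The remaining cubes are disjoint. If $U(q)$ is their union and $f_\cA=\sum_{\omega\in\cA}f_\omega$, then
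\begin{equation}\label{eq:split}
f=f^q+\sum_\cA f_\cA,\qquad f^q=f\ind_{\Omega\setminus U(q)} .
\end{equation}

$\bullet$ \emph{The transverse part.} Let $(x_q,t_q)$ be the center of $q$, and put $W(x)=(1+|x|/N)^{-d}$. For times $|t-t_q|\le N$, the kernel of the propagator, smoothly localized to $3\Omega$, decays rapidly at distances larger than $CN$. Split $Ef^q(\cdot,t_q)$ into the part within $O(N)$ of $x_q$ and the rest. Apply Corollary~\ref{cor:DZ} at scale $N$ to the former, on each of the cubes that make up $3\Omega$, and the kernel bound to the latter. This gives
\[
\int_{X\cap q}|Ef^q|^2\lessapprox N^{n/d}\int|Ef^q(x,t_q)|^2W(x-x_q)\,dx .
\]
Let $\tau$ run over dyadic cubes of side $1/N$. The weight $W$ is comparable to a function with Fourier support in $B(0,1/N)$, so the functions $Ef_\tau$ are almost orthogonal in the last integral. Moreover, for $|t|\le R$, integration by parts gives
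\[
|Ef_\tau(x,t)|^2\lesssim N^{-n}\int|Ef_\tau(y,0)|^2\,W(x+t\nabla P(\xi_\tau)-y)\,dy .
\]
Consequently,
\[
\sum_{q\in Y}\int_{X\cap q}|Ef^q|^2\lessapprox N^{n/d}\sum_\tau\|f_\tau\|_2^2\,\sup_y\sum_{q:\ \tau\not\subset U(q)}W(x_q+t_q\nabla P(\xi_\tau)-y).
\]
If $\tau\not\subset U(q)$, then $\theta(\xi_\tau)\notin\cN(q)$. So the inner sum is $O(N^{n/d-c_2})$, and
\begin{equation}\label{eq:transverse}
\sum_{q\in Y}\int_{X\cap q}|Ef^q|^2\lessapprox N^{-c_2}R^{n/d}\|f\|_2^2 .
\end{equation}

Now fix $\rho$. For each $q$, choose at most one family $\cA(q)$ in \eqref{eq:split} that comes from a slab of width $\rho$. We claim that
\begin{equation}\label{eq:tangent}
\sum_{q\in Y}\|\psi_qEf_{\cA(q)}\|_{(r_0)}^2\lessapprox\rho^{4\kappa}R^{n/d}\|f\|_2^2 .
\end{equation}
We treat the two kinds of slabs separately.

$\bullet$ \emph{Oblique slabs.} Proposition~\ref{prop:gain}(a), followed by Lemma~\ref{lem:sum} with $\lambda=1$, gives \eqref{eq:tangent} with the factor $\rho^{\eta_1}\le\rho^{4\kappa}$.

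$\bullet$ \emph{Nearly vertical slabs.} The directions of $\cA(q)$ lie within $O(\varrho)$ of a vertical hyperplane $V(q)$. Cut $Y\subset\Z^d$ into dyadic blocks of side $1/\varrho$. In each block apply Proposition~\ref{prop:tubes}(b), with $1/\varrho$ in place of $N$ and $b/16$ in place of $\kappa$. Each $q$ receives $(n-1)$-slabs of widths $\sigma_i\ge\varrho^{1/2}$ with $\sum\sigma_i^{b/16}\le\varrho^{c_1}$.

Let $\cA'(q)$ consist of the $\omega\in\cA(q)$ for which $\theta(\xi_\omega)$ lies in one of these slabs. Partition $\cA'(q)$ accordingly. The triangle inequality and Proposition~\ref{prop:gain}(b) give
\[
\|\psi_qEf_{\cA'(q)}\|_{(r_0)}^2\lessapprox\varrho^{2c_1}\sum_\omega\|\psi_qEf_\omega\|_{(r_1)}^2 .
\]
We sum this over $q$ by Lemma~\ref{lem:sum} with $\lambda=1$.

For the remaining cubes $\cA''(q)$, Lemma~\ref{lem:small} with $\ell=1$ and \eqref{eq:cylinder} give
\[
\sum_q\|\psi_qEf_{\cA''(q)}\|_{(r_0)}^2\lessapprox\sum_\omega\ \sum_{q:\ \omega\in\cA''(q)}\|\psi_qEf_\omega\|_{(r_1)}^2 .
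\]
A cylinder of radius $N$ and length $N/\varrho$ meets $O(1)$ blocks. By Proposition~\ref{prop:tubes}(b), the graph $\{q:\omega\in\cA''(q)\}$ therefore satisfies the hypothesis of Lemma~\ref{lem:sum} with $\lambda=\varrho^{c_1}$. Since $\varrho^{c_0c_1}\simeq\rho^{4\kappa}$, this proves \eqref{eq:tangent}.

$\bullet$ \emph{Conclusion.} Each $q$ has at most $\rho^{-\kappa}$ slabs of width $\rho$, and every width that occurs satisfies $\rho^\kappa\le N^{-c_2}$. Recall that $\ind_X\in\cV$. By \eqref{eq:split}, \eqref{eq:transverse} and \eqref{eq:tangent},
\[
\|Ef\|_{L^2(X)}\lessapprox\Big(N^{-c_2/2}+\sum_\rho\rho^{-\kappa}\rho^{2\kappa}\Big)R^{n/(2d)}\|f\|_2\lesssim N^{-c_2/2}R^{n/(2d)}\|f\|_2 .
\]
This is \eqref{eq:goal} with $\delta_1=c_2/2$.

Let now $X$ be arbitrary. By Corollary~\ref{cor:DZ} with $\omega=\Omega$, the cubes with $|X\cap q|\le R^{-\delta_1/2}N^n$ contribute $\lessapprox R^{n/d-c_0\delta_1/2}\|f\|_2^2$. Since $X$ is a graph, each vertical column contains at most $R^{\delta_1/2}$ of the other cubes. These split into at most $R^{\delta_1/2}$ graphs, and \eqref{eq:goal} applies to each. Theorem~\ref{thm:main} follows with $\delta=c_0\delta_1/8$. \qed

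\subsection{Proofs of the main theorems}

Theorem~\ref{thm:general} follows from Theorem~\ref{thm:main}, as explained in Section~\ref{sec:reductions}. With $\alpha=n$ and translation invariance, it gives $s_c(P)\le\frac n{2(n+1)}-\delta(n,m)$ for symbols of type $m$. By Proposition~\ref{prop:type}, this proves Theorem~\ref{thm:fractional} and the strict inequality in Theorem~\ref{thm:rigidity}. A positive definite quadratic form reduces to $|\xi|^2$ by a linear change of variables, so the remaining statement is \eqref{eq:schrodinger}. \qed

\section{The estimate of Du and Zhang for elliptic phases}\label{sec:DZ}

We prove Theorem~\ref{thm:DZ} by the induction of \cite{DZ}. For the transverse term we use the argument behind the weighted estimate of \cite{CIW}. From the previous sections we need Lemma~\ref{lem:dec} and \eqref{eq:cylinder}. The proof of \eqref{eq:cylinder} applies uniformly to $\Phi\in\cP$, and to any class of weights closed under averages of translates.

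Fix $\epsilon>0$ and a large dyadic $K$. Let $\mathbf A(R)$ be the best constant in
\[
\int|E_\Phi f|^2v^{2/d}\le\mathbf A(R)\,\lambda^{c_0}R^{n/d}\|f\|_2^2
\]
under the hypotheses of the theorem, but with \eqref{eq:frostman} required only for $s\ge K^2$. If $R\lesssim_K1$, then $\mathbf A(R)\lesssim_K1$ by the inequalities of H\"older and Bernstein, because $c_0\le2/d$. So let $R$ be large.

\subsection{Choosing the hyperplanes}

We claim that every finite set $Y\subset\Z^d$ admits hyperplanes $V(q)$, $q\in Y$, such that each tube of direction $\theta$ contains $O_K(|Y|^{1/d})$ points with $\dist(\theta,V(q))>1/K$.

Start with $V(q)=\{0\}$ and $\nu=C_K|Y|^{1/d}$. While some tube contains more than $\nu$ such points, select it and replace $V(q)$ by $V(q)+\R\theta$ at those points. At most $d|Y|/\nu$ tubes are selected. A point that reaches $V(q)=\R^d$ lies in $d$ selected tubes whose directions have determinant at least $K^{-d}$ in modulus. By the multilinear Kakeya inequality \cite{BCT,G10}, there are $O_K((|Y|/\nu)^{d/n})$ such points. This is at most $|Y|/2$ if $C_K$ is large. Start again with these points, and enlarge the other $V(q)$ to hyperplanes. The resulting bounds form a geometric series, which proves the claim.

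For each dyadic $M\lesssim\lambda R^{n/2}$, a dyadic cube of side $R$ contains $O(R^n/M)$ dyadic cubes $q$ of side $R^{1/2}$ with $v(q)\simeq M$. Apply the claim to each of these collections. Divide the frequency cube into cubes $\tau$ of side $1/K$. Say that $\tau$ is \emph{tangent} at $q$ if one of its directions lies within $1/K$ of $V(q)$.

\subsection{The transverse term}

Let $v_\tau$ be the restriction of $v$ to the cubes where $\tau$ is not tangent. Every cylinder $T$ of radius $R^{1/2}$ and length $R$, with a direction from $\tau$, satisfies
\[
v_\tau(T)\lesssim_K\sum_MM(R^n/M)^{1/d}\lesssim\Lambda:=(\lambda R^{n/2})^{n/d}R^{n/d}.
\]
The same bound holds for all averages of translates of $v_\tau$.

Put $F=\chi(t/R)E_\Phi f_\tau$, where $\chi$ is a Schwartz function with $|\chi|\ge1$ on $[0,1]$ and compact Fourier support. As in Lemma~\ref{lem:small}, we may replace $v_\tau$ by its average $\bar v_\tau$ at unit scale, which is $O_K(1)$. So with $r=(d+1)/2$,
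\[
\int|E_\Phi f_\tau|^2v_\tau^{2/d}\lesssim_K\int|F|^2\,\bar v_\tau^{1/r}.
\]
Repeat the proof of \eqref{eq:cylinder} with $y=\xi-\xi_0$ and $j=n$. It decouples $F$, at the exponent $r$, into pieces $F_\omega$ over cubes of side $R^{-1/2}$. Each $|F_\omega|^2$ is dominated by its convolution with a probability density adapted to a cylinder $T$ as above, and $|T|\simeq R^r$. Since $\|F_\omega\|_2^2\simeq R\|f_\omega\|_2^2$, the last integral is at most
\[
C_{K,\epsilon}R^\epsilon\,(\Lambda/R^r)^{1/r}R\,\|f_\tau\|_2^2=C_{K,\epsilon}R^\epsilon\lambda^{c_0}R^{n/d}\|f_\tau\|_2^2 .
\]

\subsection{The tangent term}

Let $B\subset q$ be a dyadic cube of side $K^2$. Apply \eqref{eq:cylinder} with $\rho=1/K$ to the functions $\psi_BE_\Phi f_\tau$, for the class of weights of total mass at most $v(B)$. We obtain weights $v_{\tau,B}$ in this class with
\[
\int_B\Big|\sum_{\tau\text{ tangent at }q}E_\Phi f_\tau\Big|^2v^{2/d}\le C_\epsilon K^\epsilon\sum_\tau\int|\psi_BE_\Phi f_\tau|^2v_{\tau,B}^{2/d}.
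\]
Sum over $B$ as in \eqref{eq:glue}. The weights $\sum_Bv_{\tau,B}\ind_{B+K^2j}$ satisfy the hypotheses imposed on $v$, up to a translation and a constant independent of $K$. After the rescaling \eqref{eq:rescale}, which preserves $\cP$, they satisfy these hypotheses at scale $R/K^2$ with the same $\lambda$. Together with the transverse term, this gives
\[
\mathbf A(R)\le C_\epsilon K^\epsilon\mathbf A(R/K^2)+C_{K,\epsilon}R^\epsilon .
\]
Choose $K$ so that $C_\epsilon\le K^\epsilon/2$. Then $\mathbf A(R)\lesssim_\epsilon R^\epsilon$ by induction. \qed

\end{document}
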